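\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=purple]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\rad{\operatorname{rad}}
\def\res{{\operatorname{res}}}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\K{\mathbb K}
\def\F{\mathbb F}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\p{\mathfrak p}
\def\hg{\widehat{\mathfrak g}}
\def\hW{\widehat W}
\def\Ocat{\mathcal O}
\def\Rcat{\mathcal R}
\def\Kcat{\mathcal K}
\def\Fcat{\mathcal F}
\def\X{\mathcal X}
\def\hc{\h_{\mathrm c}}
\def\hq{\h_{\mathrm q}}
\def\Ec{E_{\mathrm c}}
\def\Eq{E_{\mathrm q}}
\def\eps{\varepsilon}
\def\up{{\uparrow}}
\def\down{{\downarrow}}

\begin{document}

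\title[Restricted category $\Ocat$ at the critical level]{Restricted category $\Ocat$ at the critical level: tilting modules, Koszulity and the small quantum group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the critical block conjecture of Brundan and Stroppel, for all critical weights of an untwisted affine Kac--Moody algebra: the restricted modules of finite length form an essentially finite highest weight category whose projective, injective and tilting objects coincide. We then determine the regular integral blocks explicitly and show that they are Koszul. These blocks and the principal block of the small quantum group are two different specializations of one algebra. Already for $\mathfrak{sl}_3$, the two specializations are inequivalent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Away from the critical level, integral blocks of category $\Ocat$ for an affine Kac--Moody algebra $\hg$ are semi-infinite highest weight categories in the sense of Brundan and Stroppel \cite{BS}. At the critical level this fails, since the Feigin--Frenkel center forces Verma modules to have infinite length. Arakawa and Fiebig \cite{AF1}, \cite{AF2} therefore introduced the category $\Ocat^\res$ of {\em restricted} modules, on which the central elements of non-zero degree act as zero. Following Lusztig \cite{L}, they expected it to resemble the representation theory of a small quantum group, and to have a description like the one found for the latter by Andersen, Jantzen and Soergel \cite{AJS}.

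Brundan and Stroppel made this expectation precise in their {\em critical block conjecture} \cite[Conj.~6.9]{BS}. It predicts that the finite length objects of a regular integral restricted block form an essentially finite highest weight category, and that its indecomposable projective and tilting objects are the same. We prove this without assuming regularity or integrality. Let $\Rcat$ be the category of finite length modules in $\Ocat^\res$, and let $\X$ be the set of critical weights with the dominance order.

\begin{theorem}[Critical block theorem]\label{A}
The category $\Rcat$ is an essentially finite highest weight category with weight poset $\X$. Its standard objects are the restricted Verma modules. An indecomposable object of $\Rcat$ is projective if and only if it is injective, if and only if it is tilting. In particular, every block of $\Rcat$ is tilting-bounded and equivalent to its Ringel dual.
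\end{theorem}

The first assertion includes the facts that restricted Verma modules have finite length, and that every irreducible has a projective cover with a finite restricted Verma flag.

\vspace{2mm}

Next we describe the blocks in the original conjecture completely. Let $\hg$ be the affinization of $\g$, with Cartan subalgebra $\h\subset\g$, root system $\Phi$ and coroot lattice $Y$. To $\Phi^\vee$, Andersen, Jantzen and Soergel attach a combinatorially defined algebra $E$, which carries a $Y$-grading and a positive grading; see $\S$\ref{ajs}. The center of $E$ contains two copies $\hq$ and $\hc$ of $\h$ in degree two, and the quotients
$$
\Eq:=E/\hq E,\qquad \Ec:=E/\hc E
$$
are finite-dimensional. By \cite{AJS}, the $Y$-graded $\Eq$-modules form the principal block of graded modules over the small quantum group of the Langlands dual of $\g$.

\begin{theorem}[Regular integral blocks]\label{B}
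Let $\lambda$ be an integral critical weight with $\langle\lambda+\rho,\gamma^\vee\rangle>0$ for all $\gamma\in\Phi^+$, let $\Lambda:=\hW\cdot\lambda$, and let $Y_\lambda:=\{\mu\in Y\mid\langle\lambda+\rho,\mu\rangle=0\}$. Then the block $\Rcat_\Lambda$ is equivalent to the category of finite-dimensional $Y/Y_\lambda$-graded $\Ec$-modules.
\end{theorem}

\begin{theorem}[Koszulity]\label{C}
The algebra $\Ec$ is Koszul, and the restricted Verma modules in $\Rcat_\Lambda$ have linear projective resolutions. These modules and the indecomposable projectives are rigid. Their Loewy layers are obtained from those of the baby Verma modules and the indecomposable projectives of the small quantum group by identifying labels that differ by $Y_\lambda$.
\end{theorem}

This supplies the link with quantum groups asked for in \cite[Rem.~6.10]{BS}. One cannot improve it to an equivalence, even after coarsening the grading on the quantum side.

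\begin{proposition}\label{D}
If $\g=\mathfrak{sl}_3$ then, for every quotient $Y'$ of $Y$, the block $\Rcat_\Lambda$ is not equivalent to the category of finite-dimensional $Y'$-graded $\Eq$-modules.
\end{proposition}

The obstacle to imitating \cite{AJS} is that translation functors are not available at the critical level. In their place we construct, for each affine simple reflection, an exact self-adjoint functor $\theta$ on deformed modules. It involves only one $\mathfrak{sl}_2$-subalgebra, so it is insensitive to the level. It moves the deformation parameter, whereas the wall-crossing functors of the quantum group are linear over theirs. This is the reason that two copies of $\h$ appear.

The complex powers used to define $\theta$ come from Mathieu \cite{M} and from the Enright functors of \cite{KT2}. The functor itself is an algebraic counterpart of convolution with the free-monodromic tilting sheaves of \cite{BY}. Our input at the critical level consists of the results of Arakawa and Fiebig collected in Theorem~\ref{AF}. For Theorems~\ref{B} and \ref{C} we also use \cite{AJS} and Lusztig's character formula for quantum groups.

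The closest earlier result is Fiebig's description of the subgeneric blocks \cite{F3}, which covers $\widehat{\mathfrak{sl}}_2$. A combinatorial approach to the general case was proposed by Fiebig and Lanini \cite{FL}. There are also geometric results relating critical level modules to the small quantum group and to the noncommutative Springer resolution \cite{ABBGM}, \cite{FG}, \cite{BL}, \cite{RY}. These constrain the central character rather than requiring the Cartan subalgebra to act semisimply. Theorem~\ref{C} gives in particular the multiplicities in terms of periodic polynomials that were predicted by Feigin, Frenkel and Lusztig; we claim no priority for that numerical statement. We do not address Koszulity of singular or non-integral blocks.

\section{Restricted representations}

Let $\g$ be a complex simple Lie algebra of rank $r$ with Weyl group $W$, and let $\hg=\g[t,t^{-1}]\oplus\C c\oplus\C d$. We write $\alpha_0,\dots,\alpha_r$ for the simple roots, $e_i,f_i$ for the Chevalley generators, $\delta$ for the basic imaginary root and $\hW$ for the Weyl group of $\hg$. The critical weights are the $x\in\widehat\h^*$ with $(x+\rho)(c)=0$. For such $x$ and a real root $\beta$, the number
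$$
n_\beta(x):=\langle x+\rho,\beta^\vee\rangle
$$
depends only on the finite part $\bar\beta\in\Phi$. We call $x$ {\em antidominant} if $n_\gamma(x)\notin\Z_{>0}$ for all $\gamma\in\Phi^+$. Let $W(x)\leq W$ be generated by the $s_\gamma$ with $n_\gamma(x)\in\Z$.

Let $S$ be the symmetric algebra of $\h$ and $R$ its completion at $0$. The group $\hW$ acts on both through $W$. Let $\tau:\widehat\h\to R$ be the linear map that is the inclusion on $\h$ and kills $c$ and $d$. A {\em deformation algebra} $R'$ is one of $R$, $\C$, a localization $R_\p$ at a prime, or the residue field of $R_\p$. A {\em weight module} over $R'$ is a $\hg\otimes R'$-module $M=\bigoplus_{x\in\X}M_x$ such that $h\in\widehat\h$ acts on $M_x$ as $x(h)+\tau(h)$. Let $\Ocat_{R'}$ be the category of weight modules that are locally finite over the Borel subalgebra. It contains the Verma modules $M_{R'}(x)$, with highest weight vectors $v_x$. We omit the subscript when $R'=\C$. The autoequivalence $\Sigma$ shifts weights by $\delta$.

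The Feigin--Frenkel center gives an action of $Z=\C[p_{j,n}\mid 1\leq j\leq r,\,n\in\Z]$ on every smooth weight module. This action commutes with $[\hg,\hg]$, and $p_{j,n}$ has weight $n\delta$. A module is {\em restricted} if $p_{j,n}$ acts as zero whenever $n\neq0$. This defines $\Ocat^\res_{R'}$. It is the definition of \cite{AF2}; Proposition~\ref{twodefs} shows that it agrees with the one in \cite{AF1} and \cite{BS}. The largest restricted quotient of $M_{R'}(x)$ is the {\em restricted Verma module} $\Delta_{R'}(x)$. A {\em $\Delta$-flag} is a finite filtration with sections of this form. Below, a {\em truncation set} is a lower set $J\subset\X$ generated by finitely many weights.

\begin{theorem}[Feigin--Frenkel, Arakawa--Fiebig]\label{AF}
Let $R'$ be a deformation algebra with residue field $\K$.
\begin{enumerate}
\item $M_{R'}(x)$ is free over $R'[p_{j,n}\mid n<0]$ and is killed by $p_{j,n}$ for $n>0$. The module $\Delta_{R'}(x)$ has free weight spaces and is compatible with base change.
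\item If $J\ni x$ is a truncation set, then $L_\K(x)$ has a projective cover $P^J_{R'}(x)$ among the restricted modules with weights in $J$. It has a $\Delta$-flag, and $(P^J_{R'}(x):\Delta_{R'}(y))=[\Delta_\K(y):L_\K(x)]$ for $y\in J$.
\item If $x$ is antidominant, then $[\Delta(y):L(x)]$ is $1$ for $y\in W(x)\cdot x$ and $0$ otherwise.
\item Suppose that the only integral roots of $x$ in $\Phi$ are $\pm\gamma$, and that $n_\gamma(x)\neq0$. Let $\beta\in\{\gamma,\delta-\gamma\}$ satisfy $n_\beta(x)<0$, where $\gamma>0$. Then $[\Delta(y):L(x)]$ is $1$ for $y\in\{x,s_\beta\cdot x\}$ and $0$ otherwise.
\end{enumerate}
\end{theorem}

For (1) and (2) see \cite{AF1}, \cite{AF2} and \cite[Th.~5.4]{F2}. Parts (3) and (4) are the main theorem of \cite{AF1}. They also hold over $\K$, with integrality referring to $x+\tau$, because the algebraic closure of $\K$ is abstractly isomorphic to $\C$.

If $P\in\Ocat^\res_R$ is finitely generated and projective, then $\Hom(P,-)$ commutes with tensoring by any $R$-module. Hence $P\otimes_RR'$ is projective. Moreover, if $M$ has a $\Delta$-flag, then $\Hom(P,M)$ is free of finite rank and compatible with base change.

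\section{Wall-crossing functors at the critical level}

Fix a simple root $\alpha=\alpha_i$. Write $e,f,s$ for $e_i,f_i,s_i$, and put $a:=\tau(\alpha^\vee)$, so that $s(a)=-a$. Let $\Omega:=(\alpha^\vee+1)^2+4fe$ be the Casimir element. On a weight space $M_x$ with $m=n_\alpha(x)$ we have
\begin{equation}\label{cas}
4^kf^ke^k=\prod_{j=0}^{k-1}\big(\Omega-(m+2j+a)^2\big),\quad
4^ke^kf^k=\prod_{j=1}^{k}\big(\Omega-(m-2j+a)^2\big).
\end{equation}

\subsection{Complex powers}
Let $M_f$ denote the Ore localization of $M$ at $f$, and let $\Gamma M$ be the submodule of vectors killed by a power of $e$. Suppose that $f$ acts bijectively on a weight module $N$. Let $CN$ be spanned by symbols $f^{n+a}u$, for $u\in N_x$ and $n\in n_\alpha(x)+\Z$, which are linear in $u$ and satisfy $f^{n+1+a}u=f^{n+a}(fu)$. Let $g\in[\hg,\hg]$ act by
\begin{equation}\label{power}
g\cdot f^tu=\sum_{k\geq0}f^{t-k}\binom tk\big((-\operatorname{ad}f)^kg\big)u .
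\end{equation}
The required identities are polynomial in $t$ and hold for $t\in\Z$, so this is an action. We give $f^{n+a}u$ the weight $x-n\alpha$, use this grading to define the action of $d$, and twist the action of $R$ by $s$. Then $CN$ is a weight module. If $N$ is defined over $R_\p$, then $CN$ is defined over $R_{s\p}$, and similarly for residue fields. The map $f^{n'+a}f^{n+a}u\mapsto f^{n+n'}u$ identifies $CCN$ with $N$.

We record three facts. First, these operations preserve smoothness, and $z\in Z$ acts by $f^tu\mapsto f^tzu$. Indeed, $z$ acts on $f^tu$ through a finite sum that can be chosen independently of $t$, so this identity is again polynomial in $t$.

Second, let $\mathfrak l:=\widehat\h+\C e+\C f$. Localization, $C$ and $\Gamma$ commute with parabolic induction from $\mathfrak l$ to $\hg$. This is because induction amounts to tensoring with the enveloping algebra of the opposite nilradical, which is a locally finite $\mathfrak l$-module.

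Third, if $v$ is a singular vector of weight $x$ and $n=n_\alpha(x)$, then
\begin{equation}\label{sl2}
ef^kv=f^{k-1}k(n+a-k)v,\qquad ef^{k+a}v=f^{k-1+a}(k+a)(n-k)v .
\end{equation}
So $\kappa(v):=f^{n+a}v$ is a singular vector of weight $s\cdot x$, and $\kappa^2(v)=v$.

\begin{lemma}[Twisting]\label{twist}
Consider the modules in $\Ocat_{R'}$ such that, for every weight $x$, the image of $n_\alpha(x)+a$ in the residue field is not an integer. On these, $TM:=\Gamma(CM_f)$ is an equivalence with $T^2\cong\operatorname{Id}$. It commutes with $Z$ and with base change. It takes the Verma module of highest weight $x$ to that of highest weight $s\cdot x$, with highest weight vector $\kappa(v_x)$, and likewise for restricted Verma modules.
\end{lemma}

\begin{proof}
By hypothesis, the factors of the first product in \eqref{cas} are pairwise comaximal in $R'[\Omega]$. Since $e$ is locally nilpotent, $M$ is therefore a direct sum of eigenspaces of $\Omega$. It follows that, over $\mathfrak l$, it is a direct sum of Verma modules tensored with $R'$-modules. For these, \eqref{sl2} gives $\Gamma(M_f)=M$ and $(TM)_f=CM_f$, and shows that $T$ is exact and has the stated effect on Verma modules. Now use $C^2\cong\operatorname{Id}$ and the first two facts above.
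\end{proof}

\subsection{The functor $\theta$}
Let $\Fcat$ be the category of smooth weight modules over $R$ on which $a$ is injective and $e$ is locally nilpotent, and all of whose weights have $n_\alpha(x)\in\Z$. The element $a$ kills any weight module of this integrality type on which both $e$ and $f$ are locally nilpotent. Hence $M\subseteq M_f$ for $M\in\Fcat$. For $N=M_f$ put
$$
DN:=\{(u,f^au')\in N\oplus CN\mid u\equiv u'\bmod aN\},\qquad \theta M:=\Gamma(DN).
$$
The subspace $DN$ is a submodule, because \eqref{power} and the action of $R$ are untwisted modulo $a$. Thus $\theta$ is an endofunctor of $\Fcat$ that commutes with $Z$ and $\Sigma$.

We also need notation for gluing. Suppose that $\iota$ is a homomorphism between the reductions of modules $M$ and $M'$ modulo a scalar $b$. Then we write
$$
P[\iota]:=\{(p,q)\in M\oplus M'\mid \iota(p)\equiv q\bmod b\}.
$$
This is an extension of $M$ by $bM'$.

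\begin{theorem}[Wall-crossing]\label{theta}
\begin{enumerate}
\item The functor $\theta$ is exact, and $(\theta M)_f=DM_f$. The module $\theta M$ is a summand of $DM_f$ over the invariant ring $R^s$. It has no non-zero quotient on which $f$ is locally nilpotent.
\item The functor $\theta$ is self-adjoint.
\item Let $\{x^-,x^+\}=\{x,s\cdot x\}$ with $x^-\leq x^+$, and identify $v_{s\cdot x}$ with $\kappa(v_x)$. Then $\theta\Delta_R(x)=P[\iota]\subseteq\Delta_R(x^-)\oplus\Delta_R(x^+)$, where $\iota$ is the map modulo $a$ given by $v_{x^-}\mapsto f^{|n_\alpha(x)|}v_{x^+}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $N=M_f$. For $n>0$ put $\omega_\pm:=\Omega-(n\pm a)^2$ and $N^{(n)}:=\ker\omega_+\omega_-$. Put $N^{(0)}:=\ker(\Omega-a^2)$. The polynomials defining these kernels lie in $R^s[\Omega]$ and are pairwise comaximal. By \eqref{cas}, we get a functorial decomposition $N=\bigoplus_nN^{(n)}$, where $N^{(n)}_x=0$ unless $n\equiv n_\alpha(x)$ modulo $2$. Since $\Omega$ commutes with $f$, the map
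$$
R\otimes_{R^s}N_x\to(DN)_x,\qquad b\otimes u\mapsto(bu,f^as(b)u)
$$
is an isomorphism of $R[\Omega]$-modules. As $f$ is bijective on $DN$, the kernel of $e^k$ is the kernel of the first product in \eqref{cas}. On the $n$th summand, only the factors with $m+2j=\pm n$ fail to be invertible. With $m=n_\alpha(x)$, this gives
$$
(\theta M)^{(n)}_x=\begin{cases}
0&\text{if $m>n$,}\\
\ker\big(\omega_+:R\otimes_{R^s}N_x^{(n)}\to R\otimes_{R^s}N_x^{(n)}\big)&\text{if $-n<m\leq n$,}\\
R\otimes_{R^s}N_x^{(n)}&\text{if $m\leq-n$.}
\end{cases}
$$
In the middle case write $\omega_\pm=\omega\mp2na$, where $\omega=\Omega-n^2-a^2$ satisfies $\omega^2=4n^2a^2$ on $N^{(n)}$. As $R=R^s\oplus aR^s$, the kernel consists of the elements
$$
\omega_-(1\otimes u)=1\otimes\omega u+2na\otimes u\qquad(u\in N_x^{(n)}).
$$
So it is naturally isomorphic to $N^{(n)}_x$, and has complement $1\otimes N^{(n)}_x$. This proves all but the last assertion. By the second formula in \eqref{cas}, it also shows that $(\theta M)^{(n)}$ is generated under $e$ by the weight spaces with $m\leq-n$. These vanish in a quotient on which $f$ is locally nilpotent, so such a quotient is zero.

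\vspace{1mm}\noindent
(2) Let $M,M'\in\Fcat$ have localizations $N,N'$. Then $\Hom(M,\theta M')=\Hom(N,DN')$. Since $f$ is locally nilpotent on $N'/M'$, part (1) gives
\begin{equation}\label{loc}
\Hom(\theta M,M')=\Hom(\theta M,N')=\Hom(DN,N').
\end{equation}
After inverting $a$, a map $\phi:DN\to N'$ becomes a pair $(\phi_1,\phi_2)$ of maps on $N$ and $CN$. Such a pair sends $DN$ into $N'$ exactly when $a\phi_1(u)$ and $\phi_1(u)+\phi_2(f^au)$ lie in $N'$ for all $u\in N$. This is also the condition for
\begin{equation}\label{adj}
a\cdot(\phi_1,C\phi_2):u\mapsto\big(a\phi_1(u),-f^aa\phi_2(f^au)\big)
\end{equation}
to send $N$ into $DN'$. So \eqref{adj} is the required natural bijection.

\vspace{1mm}\noindent
(3) For a Verma module $M$ over $\mathfrak l$, formula \eqref{sl2} shows that $\Gamma(M_f)=M$ and that $\Gamma(CM_f)$ is the Verma module generated by $\kappa(v_x)$. Modulo $a$, the vectors $v_x$ and $\kappa(v_x)$ become $v_x$ and $f^{n_\alpha(x)}v_x$. This proves the analog of (3) for Verma modules over $\mathfrak l$, and hence over $\hg$ by induction. By exactness, $\theta\Delta_R(x)$ is the largest restricted quotient of $\theta M_R(x)$. By the freeness in Theorem~\ref{AF}(1), passing to this quotient turns the Verma flag into a $\Delta$-flag. The result follows.
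\end{proof}

\begin{lemma}\label{cons}
Let $M\in\Fcat$ be restricted with a $\Delta$-flag. Then so is $\theta M$, and $f$ acts injectively on $\theta M\otimes_R\C$. If $M$ is projective in $\Ocat_R^\res$, then so is $\theta M$.
\end{lemma}

\begin{proof}
The first claim follows from Theorem~\ref{theta}(1),(3). Let $R^s_+$ be the maximal ideal of $R^s$, so that $R/R^s_+R=\C[a]/(a^2)$. As $\theta M$ is flat, multiplication by $a$ embeds $\theta M\otimes_R\C$ into $\theta M/R^s_+\theta M$. By Theorem~\ref{theta}(1), this embeds into $DM_f/R^s_+DM_f$, on which $f$ is bijective.

Now suppose that $M$ is projective. Let $J$ be a truncation set containing the weights of $\theta M$. Choose a surjection $P\to\theta M$ from a finite sum of modules $P_R^J(y)$ in $\Fcat$. By adjunction, $\Hom(\theta M,P)\to\Hom(\theta M,\theta M)$ is identified with $\Hom(M,\theta P)\to\Hom(M,\theta\theta M)$, which is onto. So $\theta M$ is a summand of $P$. This holds for all large $J$, hence $\theta M$ is projective.
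\end{proof}

\section{The critical block conjecture}

\subsection{Finiteness}
Write $x\to s_i\cdot x$ if $n_{\alpha_i}(x)\notin\Z_{>0}$. The next lemma is a version of \cite[Lem.~1.4]{AK}.

\begin{lemma}\label{walk}
From every $x\in\X$ there is a chain of arrows to an antidominant weight.
\end{lemma}

\begin{proof}
We use only arrows with $\operatorname{Re}n_{\alpha_i}(x)\leq0$. Those with $i\neq0$ allow us to arrange that $\operatorname{Re}n_\gamma(x)\geq0$ for all $\gamma\in\Phi^+$. Choose $w\in\hW$, with image the longest element $w_0\in W$, such that $w(\gamma+n\delta)>0$ for all $\gamma\in\Phi^+$ and $n\geq0$. The product of $w_0$ with a suitable regular translation will do. Every positive root $\beta$ with $w\beta<0$ then has $\bar\beta<0$, so $\operatorname{Re}n_\beta(x)\leq0$. A reduced expression for $w$ therefore gives a chain from $x$ to $w\cdot x$, which is antidominant.
\end{proof}

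\begin{proposition}\label{finite}
For every $x\in\X$, the module $L(x)$ has a projective cover $P_R(x)$ in $\Ocat^\res_R$ with a $\Delta$-flag. If $x\to s\cdot x$ and $n_\alpha(x)\in\Z$, then $P_R(x)$ is a summand of both $\theta P_R(s\cdot x)$ and $\theta P_R(x)$.
\end{proposition}

\begin{proof}
Call $x$ {\em finite} if $[\Delta(y):L(x)]\neq0$ for only finitely many $y$. In that case $P_R^J(x)$ is independent of $J$ for large $J$ by Theorem~\ref{AF}(2), and it is the required projective cover. Antidominant weights are finite by Theorem~\ref{AF}(3). By Lemma~\ref{walk}, it remains to show that $x$ is finite whenever $x\to s\cdot x$ and $s\cdot x$ is finite.

If $n_\alpha(x)\notin\Z$, this follows from Lemma~\ref{twist} over $\C$. Otherwise $x\leq s\cdot x$, and Theorem~\ref{theta} gives surjections
$$
\theta P_R(s\cdot x)\twoheadrightarrow\theta\Delta_R(s\cdot x)\twoheadrightarrow\Delta_R(x).
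$$
The first module is projective with a $\Delta$-flag by Lemma~\ref{cons}. So it has $P_R^J(x)$ as a summand for all large $J$, and $x$ is finite. The same argument shows that $P_R(x)$ is a summand of $\theta P_R(x)$.
\end{proof}

By the Kac--Kazhdan theorem, the composition factors of $\Delta(y)$ have highest weights in $W(y)\cdot y+\Z\delta$. This set is finite modulo $\Z\delta$, and $[\Delta(y):L(x+k\delta)]=[\Delta(y-k\delta):L(x)]$. So Proposition~\ref{finite} implies that $\Delta(y)$ has finite length. Hence $P(x):=P_R(x)\otimes_R\C$ is a projective cover of $L(x)$ in $\Rcat$. Its restricted dual $I(x)$ is an injective hull. The module $\Delta(x)$ is the projective cover of $L(x)$ among restricted modules with weights $\leq x$. The kernel of $P(x)\to\Delta(x)$ has a $\Delta$-flag with sections $\Delta(y)$ for $y>x$. Thus $\Rcat$ is an essentially finite highest weight category in the sense of \cite[$\S$3.2]{BS}.

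\subsection{Projectives are tilting}

\begin{lemma}\label{big}
Suppose that $x$ is antidominant. Then $P(x)$ is injective. Moreover, its top $d$-eigenspace generates it, and is the projective cover of $L_\g(x|_\h)$ in category $\Ocat$ for $\g$.
\end{lemma}

\begin{proof}
By Theorem~\ref{AF}, a $\Delta$-flag of $P(x)$ contains each $\Delta(y)$ with $y\in W(x)\cdot x$ once, and nothing else. So the top eigenspace $P^0$ generates $P(x)$, and it has the character of the stated projective cover. A proper $\g$-submodule of $P^0$ generates a proper submodule of $P(x)$. Hence $P^0$ has irreducible head $L_\g(x|_\h)$, so it is that projective cover. In particular $P^0$ is self-dual \cite[$\S$7.16]{H} and has irreducible socle.

\vspace{1mm}\noindent
Claim: {\em If $L(z)\subseteq P(x)$, then $z$ is antidominant.}
Suppose not. Choose a counterexample $(x,z)$ and $\gamma\in\Phi^+$ with $n_\gamma(z)\in\Z_{>0}$, such that the height of $\gamma$ is minimal. If $\gamma=\alpha_i$, then $f_i$ is locally nilpotent on $L(z)$. But $f_i$ is injective on $P(x)$ by Proposition~\ref{finite} and Lemma~\ref{cons}, a contradiction. Otherwise pick $i\neq0$ such that $s_i\gamma$ has smaller height than $\gamma$. If $n_{\alpha_i}(z)\in\Z$, then one of $n_{\alpha_i}(z)$ and $n_{s_i\gamma}(z)$ is a positive integer. If not, Lemma~\ref{twist} gives the counterexample $(s_i\cdot x,s_i\cdot z)$ with root $s_i\gamma$. Both contradict minimality.

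\vspace{1mm}
By Theorem~\ref{AF}(3), the only composition factor of $P(x)$ with antidominant highest weight is $L(x)$. So every irreducible submodule of $P(x)$ meets $P^0$, and the socle of $P(x)$ is a single copy of $L(x)$. Thus $P(x)$ embeds into $I(x)$, which has the same character.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The highest weight structure has been established. We treat the rest in three steps.

\vspace{1mm}\noindent
Step 1: {\em $P(x)$ is tilting if and only if $\Ext^k(\Delta_R(y),P_R(x))=0$ in $\Ocat_R^\res$ for all $y$ and all $k>0$.}
By Proposition~\ref{finite}, $\Delta_R(y)$ has a resolution by finite sums of modules $P_R(z)$. Applying $\Hom(-,P_R(x))$ gives a complex of free $R$-modules of finite rank, whose reduction computes $\Ext^\bullet_\Rcat(\Delta(y),P(x))$. Since $R$ is a regular local ring, this complex is exact in positive degrees if and only if its reduction is. Now use the homological criterion for costandard flags \cite[$\S$3.2]{BS}.

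\vspace{1mm}\noindent
Step 2: {\em Every $P(x)$ is tilting.}
For antidominant $x$ this follows from Lemma~\ref{big}. Suppose that $x\to s\cdot x$ and that $P(s\cdot x)$ is tilting. If $n_\alpha(x)\notin\Z$, apply Lemma~\ref{twist}. Otherwise we need only consider $y$ with $n_\alpha(y)\in\Z$. The functor $\theta$ takes a resolution as in Step~1 to a projective resolution of $\theta\Delta_R(y)$, which has a $\Delta$-flag. So for $k>0$ we have
$$
\Ext^k(\Delta_R(y),\theta P_R(s\cdot x))\cong\Ext^k(\theta\Delta_R(y),P_R(s\cdot x))=0 .
$$
As $P_R(x)$ is a summand of $\theta P_R(s\cdot x)$, Step~1 shows that $P(x)$ is tilting. Lemma~\ref{walk} completes the induction.

\vspace{1mm}\noindent
Step 3: {\em Conclusion.}
Indecomposable tilting objects are classified by their highest weights \cite[$\S$4.3]{BS}. Let $\hat x$ be the highest weight of $P(x)$. The dual $I(x)$ is also tilting with highest weight $\hat x$, so $P(x)\cong I(x)$. The map $x\mapsto\hat x$ is injective, commutes with adding $\delta$, and preserves each set $W(x)\cdot x+\Z\delta$. These sets are finite modulo $\Z\delta$, so the map is bijective. Hence every indecomposable tilting object is projective. Finally, the matrix defining tilting-boundedness is now the Cartan matrix, and the Ringel duality functor of \cite[$\S$4.5]{BS} is the equivalence defined by a projective generator.
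\end{proof}

\subsection{The two notions of restrictedness}
In \cite{AF1} and \cite{BS}, a module in a critical block of $\Ocat$ is called restricted if it is killed by all natural transformations $\Sigma^n\to\operatorname{Id}$ with $n\neq0$ on that block. As in \cite{AF1}, these are taken to be compatible with $\Sigma$.

\begin{proposition}\label{twodefs}
This notion coincides with ours.
\end{proposition}

\begin{proof}
Let $z$ be such a transformation, viewed as an operator of weight $n\delta$ on every module in the block. We show that, on any finitely generated module, $z$ agrees with an element of $Z$ of the same weight. It suffices to treat a projective $P$ in a truncation of the unrestricted block to a set $J$; such a $P$ has a finite Verma flag. Denote the indecomposable ones by $\widetilde P^J(y)$, and let $x+\Z\delta$ be the set of antidominant weights of the block. Consider the exact functor
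$$
\mathbb V(M):=\bigoplus_m\varinjlim_{J'}\Hom(\widetilde P^{J'}(x+m\delta),M)
$$
with values in graded $Z$-modules. Take $m_0\ll0$ and put $\Pi:=\widetilde P^J(x+m_0\delta)$.

Let $I\subset Z$ be the ideal generated by the $p_{j,k}$ with $k\neq0$. By Theorem~\ref{AF}(3), $\mathbb V(\Pi)/I\mathbb V(\Pi)=\End(P(x+m_0\delta))$. The $p_{j,0}$ act on the top $d$-eigenspace as generators of the center of $U(\g)$. So by Lemma~\ref{big} and Soergel's Endomorphismensatz \cite{S}, this quotient is generated over $Z$ by the identity map. The ideal generated by the $p_{j,k}$ with $k>0$ acts nilpotently on $\Pi$, and $\mathbb V(\Pi)$ is bounded above. By Nakayama's lemma, $\mathbb V(\Pi)$ too is generated by the identity. Hence $z$ agrees on $\Pi$ with some $z'\in Z$ of weight $n\delta$.

For $m\geq m_0$, the module $\widetilde P^J(x+m\delta)$ is a quotient of a shift of $\Pi$, so $z-z'$ kills it. Therefore $(z-z')P$ has no composition factor $L(x+m\delta)$ with $m\geq m_0+n$. On the other hand, a non-zero weight vector of $P$ generates a submodule that has a Verma subquotient of at least the same $d$-degree. That Verma module has a composition factor with antidominant highest weight in its top degree. Apply this to the images of generators of $P$ under $z-z'$, whose degrees do not depend on $m_0$. For $m_0\ll0$ we conclude that $z=z'$ on $P$.
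\end{proof}

\section{Regular blocks and the small quantum group}

\subsection{The Andersen--Jantzen--Soergel algebra}\label{ajs}
View the real roots as affine functions on $\h_{\mathbb R}$, with $\delta=1$, and let $A_0$ be the fundamental alcove. For an alcove $A$, let $As$ be its neighbor across the wall of type $s$. For $\gamma\in\Phi^+$, let $\gamma\up A$ be the reflection of $A$ in the hyperplane $\gamma=n$, where $n-1<\gamma<n$ on $A$. Write $\gamma\down$ for the inverse operation. The relations $A<\gamma\up A$ generate a partial order on alcoves.

Grade $S$ with $\h$ in degree two. Let $S^\emptyset$ be obtained from $S$ by inverting all coroots, and $S^\gamma$ by inverting all except $\pm\gamma^\vee$. An object $N$ of the category $\Kcat$ consists of graded $S^\emptyset$-modules $N(A)$ and graded $S^\gamma$-submodules $N(A,\gamma)\subseteq N(A)\oplus N(\gamma\up A)$. A morphism is a family of $S^\emptyset$-linear maps preserving these submodules; we allow morphisms of all degrees. The lattice $Y$ acts on $\Kcat$ by translation.

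Define $H\in\Kcat$ by $H(A)=S^\emptyset$ for $A\in WA_0$, by $H(A)=0$ otherwise, and by
\begin{equation}\label{H}
H(A,\gamma)=\begin{cases}
\{(b,b')\in(S^\gamma)^2\mid b\equiv b'\bmod\gamma^\vee\}&\text{if $A,\gamma\up A\in WA_0$,}\\
\gamma^\vee S^\gamma&\text{if only $A\in WA_0$,}\\
S^\gamma&\text{if only $\gamma\up A\in WA_0$.}
\end{cases}
\end{equation}
Define $\vartheta_sN$ by $(\vartheta_sN)(A)=N(A)\oplus N(As)$ and
\begin{equation}\label{vartheta}
(\vartheta_sN)(A,\gamma)=\begin{cases}
N(A,\gamma)\oplus N(As,\gamma)&\text{if $As\neq\gamma\up A,\gamma\down A$,}\\
\{(u,u')\in N(A,\gamma)^2\mid u-u'\in\gamma^\vee N(A,\gamma)\}&\text{if $As=\gamma\up A$,}\\
\gamma^\vee N(As,\gamma)\oplus N(\gamma\up A,\gamma)&\text{if $As=\gamma\down A$.}
\end{cases}
\end{equation}
We call an object {\em special} if it is obtained from a translate of $H$ by applying a sequence of functors $\vartheta_s$. These formulas are Fiebig's form \cite[$\S\S$5--6]{F1} of the definitions in \cite{AJS}; see also \cite[$\S$3]{Abe}.

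Fix a root of unity of large prime order, so that Lusztig's character formula holds by \cite{KL}, \cite{KT1}. Let $\mathcal U$ be the principal block of finite-dimensional graded modules over the small quantum group with root system $\Phi^\vee$. It is an essentially finite highest weight category indexed by alcoves, whose standard objects are the baby Verma modules. The following is contained in \cite[$\S\S$9--18]{AJS}.

\begin{theorem}[Andersen--Jantzen--Soergel]\label{AJS}
Up to grading shift, the indecomposable summands of special objects form a family $Q_A$ indexed by alcoves. Here $Q_A(A)$ has rank one, and $Q_A(B)=0$ unless $B\geq A$. The spaces $\Hom(Q_A,Q_B)$ are free over $S$. Their completions are the morphism spaces between the deformed indecomposable projectives of $\mathcal U$, and $Q_A(B)$ corresponds to the generic multiplicity space of the baby Verma module indexed by $B$. The gradings on the $Q_A$ can be normalized so that, with $A,B$ running over representatives modulo $Y$, the algebra
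$$
E:=\Big(\bigoplus_{A,B}\bigoplus_{\mu\in Y}\Hom(Q_A,Q_{B+\mu})\Big)^{\operatorname{op}}
$$
is positively graded and $\Eq=E\otimes_S\C$ is Koszul. The category $\mathcal U$ is equivalent to that of finite-dimensional $Y$-graded $\Eq$-modules.
\end{theorem}

This action of $S$ defines $\hq\subset E$; we call it the {\em q-action}. For the {\em c-action}, let $b\in S$ act on $N(w^{-1}A_0)$ as $w^{-1}(b)$, for $w\in\hW$. On the two summands of $N(A)\oplus N(\gamma\up A)$, it acts by scalars that are congruent modulo $\gamma^\vee$. By induction using \eqref{H} and \eqref{vartheta}, for special $N$ the module $N(A,\gamma)$ is free over $S^\gamma$ and stable under all such congruent pairs of scalars. So the c-action is by central endomorphisms, and this defines $\hc\subset E$.

Now fix $\lambda$ and $\Lambda$ as in Theorem~\ref{B}. By \cite{AF2}, $\Lambda$ indexes a block. Define a map from alcoves onto $\Lambda$ by
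$$
\pi(w^{-1}A_0):=w\cdot\lambda .
$$
Then $\pi(As)=s\cdot\pi(A)$. An {\em edge} is a pair $\eps=(x,s_\beta\cdot x)$ in $\Lambda$, where $\beta$ is a real root with $0<\beta<\delta$ and $n_\beta(x)<0$. We call $\beta$ its {\em root}. Let $A=w^{-1}A_0$, and suppose that $n-1<\gamma'<n$ on $A$. Then $(\pi(A),\pi(\gamma'\up A))$ is the edge with root $\beta=w(n\delta-\gamma')$. Every edge starting at $\pi(A)$ arises in this way from a unique $\gamma'\in\Phi^+$. The three cases of \eqref{vartheta} correspond to $\bar\beta\neq\pm\bar\alpha$, to $\beta=\alpha$, and to $\beta=\delta-\alpha$, where $s=s_\alpha$. Going up twice shows that
$$
\pi(A+\mu)=\pi(A)+\langle\lambda+\rho,\mu\rangle\delta\qquad(\mu\in Y).
$$
As $\lambda$ is regular, the fibers of $\pi$ are the $Y_\lambda$-orbits.

\subsection{Localization in codimension one}
For an edge $\eps=(x,y)$ with root $\beta$, let $R_\eps$ be the localization of $R$ at the prime $(\bar\beta^\vee)$, and let $\K$ be its residue field. Let $\mathfrak n^-$ be the subalgebra of $\hg$ generated by the $f_i$. The {\em commutative image} of an element of $U(\mathfrak n^-)$ of given weight is its image in the polynomial ring in $f_0,\dots,f_r$. It is a scalar times a monomial, and we call the element {\em normalized} if the scalar is $1$.

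\begin{lemma}\label{edge}
The space $\Hom(M_\K(x),M_\K(y))$ is one-dimensional. It is spanned by a map $\iota_\eps:v_x\mapsto\sigma v_y$ with $\sigma$ normalized. The module
$$
P_\eps:=P[\iota_\eps]\subset\Delta_{R_\eps}(x)\oplus\Delta_{R_\eps}(y)
$$
is the projective cover of $L_\K(x)$ in $\Ocat^\res_{R_\eps}$. If $\alpha$ is a simple root with $\bar\alpha\neq\pm\bar\beta$, then $TP_\eps=P_{s\eps}$, where $s\eps:=(s\cdot x,s\cdot y)$.
\end{lemma}

\begin{proof}
First suppose that $\beta=\alpha_i$ is simple, and let $n=n_\beta(y)$. The $x$-weight space of $M_\K(y)$ is spanned by the singular vector $f_i^nv_y$, so $\sigma=f_i^n$. Lift the surjection $P_{R_\eps}(x)\to\Delta_{R_\eps}(x)$ to $P_\eps$. The image contains $(v_x,bf_i^nv_y)$ for a unit $b$. Applying $e_i^n$ gives a unit times $(0,\bar\beta^\vee v_y)$ by \eqref{sl2}. So the lift is onto. It is an isomorphism by Theorem~\ref{AF}(2),(4).

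Next suppose that $\bar\alpha\neq\pm\bar\beta$. Then $s\eps$ is an edge with root $s\beta$, and Lemma~\ref{twist} applies over $R_\eps$ and $\K$. If $\iota(v_x)=\sigma v_y$, then
$$
(T\iota)(\kappa v_x)=f^{n_\alpha(x)+a}\,\sigma\,f^{-n_\alpha(y)-a}\,\kappa v_y .
$$
Conjugation by a power of $f$ does not change the commutative image. Hence $T$ takes normalized maps to normalized maps. Also $TP[\iota]=P[T\iota]$ by exactness. So the first three assertions for $\eps$ imply them for $s\eps$, and imply that $TP_\eps=P_{s\eps}$.

Finally, if $\beta$ is not simple, choose a simple $\alpha$ with $s\beta<\beta$. Then $\bar\alpha\neq\pm\bar\beta$ because $\beta<\delta$. Induction on the height of $\beta$ finishes the proof.
\end{proof}

In particular $\iota_\eps$ induces a non-zero map $\Delta_\K(x)\to\Delta_\K(y)$. Both modules have length two, so the image of this map is the radical $L_\K(x)$ of $\Delta_\K(y)$.

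Let $\F$ be the fraction field of $R$. Let $M\in\Ocat_R^\res$ have a $\Delta$-flag with highest weights in $\Lambda$, and put $M^x:=\Hom(\Delta_\F(x),M\otimes\F)$. This is the space of singular vectors of weight $x$. Define lattices
$$
V_\eps(M):=\Hom(P_\eps,M\otimes R_\eps)\subset M^x\oplus M^y,\qquad
V_{x,\p}(M):=\Hom(\Delta_{R_\p}(x),M_\p)\subset M^x .
$$
Here $\eps=(x,y)$ is an edge, and $\p$ is a prime of height one not containing a coroot. For such $\p$, and for $\p=0$, the modules $\Delta_{R_\p}(x)$ are projective by Theorem~\ref{AF}(2),(3).

\begin{lemma}\label{ff}
If $M,M'$ are two such modules, then $\Hom(M,M')$ is the space of families of linear maps $M^x\to(M')^x$ that preserve all the lattices $V_\eps$ and $V_{x,\p}$.
\end{lemma}

\begin{proof}
Such a family is the same as a homomorphism $M\otimes\F\to M'\otimes\F$, since these modules are semisimple. As $M'$ has free weight spaces, it is the intersection of its localizations at primes of height one. Each such localization of $M$ is generated by the images of the projectives used to define the lattices.
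\end{proof}

For a special object $N$, let $\pi_*N$ be the following system of spaces and lattices. Its space at $x$ is $\bigoplus_{\pi(A)=x}N(A)\otimes_S\F$. Its lattice at $(x,\p)$ is $\bigoplus_{\pi(A)=x}N(A)\otimes_SR_\p$. Its lattice at $\eps$ is the sum of the $N(A,\gamma')\otimes_SR_\eps$ over the pairs $(A,\gamma')$ giving $\eps$. All tensor products here use the c-action. We say that $M$ {\em realizes} $N$ if its spaces and lattices are isomorphic to $\pi_*N$.

\begin{lemma}\label{start}
The module $\Xi:=P_R(w_0\cdot\lambda)$ realizes $H$.
\end{lemma}

\begin{proof}
For $y\in W\cdot\lambda$, choose a generator $\phi_y$ of the rank one module $\Hom(\Xi,\Delta_R(y))$. These maps identify $\Xi^y$ with $\F$, and each $V_{y,\p}(\Xi)$ with $R_\p$. Let $\xi\in\Xi$ be a generator of weight $w_0\cdot\lambda$. The vector $\phi_y(\xi)$ lies in the top $d$-eigenspace, which is a Verma module for $\g$. Its reduction to $\C$ is non-zero and generates the socle of that Verma module, by Lemma~\ref{big}. So the reduction is a multiple of a monomial in the $f_i$ applied to $v_y$. We can therefore rescale $\phi_y$ by a unit so that $\phi_y(\xi)=\sigma_yv_y$ with $\sigma_y$ normalized.

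Localized at $\gamma^\vee$, the module $\Xi$ is projective. It is thus the direct sum of modules $P_\eps$, one for each edge $\eps=(x,y)$ in $W\cdot\lambda$ with root $\gamma$. Since $\phi_x$ and $\phi_y$ remain generators, they map this summand onto $P[b\iota_\eps]$ for some $b\in\K^\times$. Taking commutative images in $b\iota_\eps\phi_x(\xi)\equiv\phi_y(\xi)$ gives $b=1$.

It remains to compute $V_\eps(P_{\eps'})$ for edges defined over the same ring $R_\eps$. Clearly $V_\eps(P_\eps)$ consists of the congruent pairs. If $\eps'=(x',x)$, then $P_\eps$ projects onto $\Delta_{R_\eps}(x)$, while $P_{\eps'}$ meets $\Delta_{R_\eps}(x)$ in $\gamma^\vee\Delta_{R_\eps}(x)$. So the lattice is $\gamma^\vee R_\eps$. If $\eps'=(y,y')$, then the projection of $P_\eps$ to $\Delta_{R_\eps}(y)$ and the intersection of $P_{\eps'}$ with it are both the preimage of $\rad\Delta_\K(y)$. So the lattice is $R_\eps$. This is \eqref{H}.
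\end{proof}

\begin{lemma}\label{step}
If $M$ realizes $N$, then $\theta M$ realizes $\vartheta_sN$.
\end{lemma}

\begin{proof}
Using $\kappa$, identify $(\theta M)^x$ with $M^x\oplus M^{s\cdot x}$. The scalars on the second summand are twisted by $s$, just as for the c-action on $\vartheta_sN$. At a prime $\p$ not containing $a$ we have $(\theta M)_\p=M_\p\oplus T(M_{s\p})$. By Lemmas~\ref{twist} and \ref{edge}, this takes care of the lattices $V_{x,\p}$ and of the first case of \eqref{vartheta}.

In the other two cases, $R_\eps$ is the localization at $(a)$. We replace $M$ by $M\otimes R_\eps$ and write $\Delta(x)$ for $\Delta_{R_\eps}(x)$. Let $\eps=(x,y)$ and $P=P_\eps$. We have $V_\eps(\theta M)=\Hom(P_f,DM_f)$.

\vspace{1mm}\noindent
Case 1: $\beta=\alpha$. Here $y=s\cdot x$ and $P=\theta\Delta(x)$, so $P_f=D\Delta(x)_f$. Interchanging the summands of $\Delta(x)_f\oplus C\Delta(x)_f$ gives an isomorphism $j:P_f\to CP_f$. It satisfies $j(p)\equiv f^ap$ modulo $a$: if $p=(u,f^au')$ with $u-u'=au''$, then the difference is $\pm a\cdot(f^au'',u'')$.

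By \eqref{loc}, $\Hom(P_f,M_f)=V_\eps(M)$. So a map $P_f\to M_f\oplus CM_f$ has the form $(\phi,C\phi'\circ j)$ with $\phi,\phi'\in V_\eps(M)$. It lands in $DM_f$ if and only if $\phi-\phi'\in aV_\eps(M)$. Its components in $(\theta M)^x$ and $(\theta M)^y$, both identified with $M^x\oplus M^y$, are
$$
u=(\phi_x,\phi'_y),\qquad u'=(\phi'_x,\phi_y).
$$
The lattice $V_\eps(M)$ is stable under $(a,0)$ and $(0,a)$. Hence the conditions on $\phi,\phi'$ are equivalent to $u,u'\in V_\eps(M)$ and $u-u'\in(a,-a)V_\eps(M)$. Up to sign, $(a,-a)$ is the q-action of the coroot $(\gamma')^\vee$ for this edge. This is the second case of \eqref{vartheta}.

\vspace{1mm}\noindent
Case 2: $\beta=\delta-\alpha$. Now $n_\alpha(x)>0$, so $f$ is locally nilpotent on $L_\K(x)$, which is the image of $\iota_\eps$. Thus $\iota_\eps$ vanishes after localizing at $f$, and $P_f=\Delta(x)_f\oplus a\Delta(y)_f$. Therefore
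$$
V_\eps(\theta M)=\Hom(\Delta(x),\theta M)\oplus a^{-1}\Hom(\Delta(y),\theta M).
$$
By Theorem~\ref{theta}(3), $\theta\Delta(x)=P_{(s\cdot x,x)}$ and $\theta\Delta(y)=P_{(y,s\cdot y)}$. The adjunction \eqref{adj} is multiplication by $a$ on $(\theta M)^x$ and on $(\theta M)^y$. Up to sign, this is the q-action of $(\gamma')^\vee$ on each of them. So
$$
V_\eps(\theta M)=(\gamma')^\vee V_{(s\cdot x,x)}(M)\oplus V_{(y,s\cdot y)}(M),
$$
which is the third case of \eqref{vartheta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Translation by $\mu\in Y$ corresponds to $\Sigma^{\langle\lambda+\rho,\mu\rangle}$. So by Lemmas~\ref{start}, \ref{step} and \ref{cons}, every special object $N$ is realized by a projective module $M$. Let $M'$ realize $N'$. By Lemma~\ref{ff}, a map $M\to M'$ is a matrix of maps from the $N(A)$ to the $N'(A+\mu)$, with $\mu\in Y_\lambda$, that preserves the lattices. The lattices are direct sums over the fibers of $\pi$. Hence the matrix preserves them if and only if its part belonging to each fixed $\mu$ does.

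The modules $N(A)$ and $N(A,\gamma')$ are reflexive, so they are determined by their localizations in codimension one. Also, the flat base change $S\to R$ commutes with the finite intersections that define morphism spaces in $\Kcat$. We obtain an isomorphism
\begin{equation}\label{main}
\Hom(M,M')\cong R\otimes_S\bigoplus_{\mu\in Y_\lambda}\Hom_\Kcat(N,N'+\mu),
\end{equation}
where $S$ acts by the c-action. It is compatible with composition.

Consequently each $Q_A$ corresponds to a projective summand of such a module $M$. The endomorphism ring of this summand is the completion of a positively graded ring with degree zero part $\C$, so it is local. The lowest weight in its $\Delta$-flag is $\pi(A)$, as $\pi$ is strictly increasing. So the summand is $P_R(\pi(A))$. All projective covers in the block arise in this way. Reducing \eqref{main} modulo $\hc$ proves the theorem.
\end{proof}

\subsection{Koszulity}
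We shall apply two results on finite highest weight categories to essentially finite ones. This is done by passing to a lower set of weights and then to a finite upper set in it, as in \cite[$\S$3.2]{BS}. These truncations take minimal projective resolutions of standard objects to minimal projective resolutions of standard objects. If they are large enough, they leave any given finite part of any minimal resolution unchanged.

\begin{lemma}\label{linear}
The left and right standard modules of $\mathcal U$ have linear projective resolutions.
\end{lemma}

\begin{proof}
This is a standard consequence of Koszulity and parity vanishing; we recall the argument. For Lusztig's quantum group, the character formula implies that $\Ext^k(L(A),H^0(B))=0$ unless $k$ has the parity of the number of hyperplanes between $A$ and $B$ \cite{CPS2}. As in \cite{CPS1}, the same follows for irreducible and costandard objects of $\mathcal U$. Indeed, their $\Ext^k$ is the direct limit of the groups $\Ext^k(L(A+\mu),H^0(B+\mu))$ over dominant $\mu\in Y$. This uses Kempf vanishing, Steinberg's tensor product theorem, and the description of the injective hull of the trivial module for the Borel subgroup as the union of the modules $V(\mu)^*\otimes\C_\mu$.

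By duality, parity vanishing also holds for standard objects. By \cite[Th.~4.3]{CPS2}, the maps $\Ext^k(L,L')\to\Ext^k(\Delta,L')$ and $\Ext^k(L',L)\to\Ext^k(L',\nabla)$ are then onto, where $\Delta$ and $\nabla$ are the standard and costandard objects attached to $L$. These maps respect the grading, and their sources are concentrated in degree $k$ because $\Eq$ is Koszul.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
For an alcove $A$, let $\mathbf\Delta(A)$ and $\mathbf\Delta'(A)$ be the images of
$$
\bigoplus_B\Hom(Q_B,Q_A)\quad\text{and}\quad\bigoplus_B\Hom(Q_A,Q_B)
$$
under evaluation at $A$. They are graded left and right $E$-modules.

We identify their completions in either of the two deformed categories, using Theorem~\ref{AJS} or \eqref{main}. Let $P$ be the projective corresponding to $Q_A$, let $\Delta$ be its standard quotient, and let $P'$ be any indecomposable projective. The image of $\Hom(P',P)$ under evaluation is $\Hom(P',\Delta)$, by projectivity of $P'$. The image of $\Hom(P,P')$ is $\Hom(P,X)$, where $X$ is the subquotient of $P'$ formed by all copies of $\Delta$ in an ordered standard flag. Both spaces are free and commute with reduction to $\C$.

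It follows that $\mathbf\Delta(A)$, $\mathbf\Delta'(A)$ and $E$ are free over $S$ for both actions. Moreover, the reductions of the first two modulo $\hq$ are the left and right standard modules of $\mathcal U$. Their reductions modulo $\hc$ are those of $\Rcat_\Lambda$ indexed by $\pi(A)$.

Take minimal graded projective resolutions of $\mathbf\Delta(A)$ and $\mathbf\Delta'(A)$ over $E$. By freeness, they remain minimal resolutions modulo $\hq$ and modulo $\hc$. They are linear modulo $\hq$ by Lemma~\ref{linear}. Hence they are linear, and so are their reductions modulo $\hc$. A positively graded quasi-hereditary algebra whose left and right standard modules have linear resolutions is Koszul \cite[Th.~1.4]{ADL}. Thus $\Ec$ is Koszul.

By Theorem~\ref{A}, $P(x)$ has irreducible socle. So does $\Delta(x)$, since it embeds into an indecomposable tilting module. As $\Ec$ is generated in degree one, the radical, socle and grading filtrations of these modules coincide \cite[Prop.~2.4.1]{BGS}. Finally, the two reductions of a graded module that is free for both actions have the same graded composition multiplicities. This gives the statement about Loewy layers.
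\end{proof}

\section{An example}

Let $\g=\mathfrak{sl}_3$. The objects $Q_A$ are well known in this case \cite[$\S$19]{AJS}. For each vertex $\nu$ there is a {\em hexagon} $H_\nu$, supported on the six alcoves around $\nu$. There is also a {\em star} $\vartheta_sH_\nu$, where $s$ is the type of the outer walls of the hexagon, which is supported on twelve alcoves. These exhaust the $Q_A$, and every $Q_A(B)$ has rank at most one. We make three observations.

\begin{enumerate}
\item[(a)] $\Hom(H_\nu,H_{\nu+\mu})=0$ for $0\neq\mu\in Y$, since the supports are disjoint.
\item[(b)] Suppose that there is a non-zero morphism of degree one between $Q_A$ and $Q_B$. Then $A$ and $B$ are comparable, say $A>B$. In each direction, the degree one morphisms embed into $\mathbf\Delta(A)$ or $\mathbf\Delta'(A)$. So they span a line (using the duality on $\mathcal U$), and non-zero ones are non-zero at the alcove $A$. Hence the composites of two opposite ones are non-zero in $E$.
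\item[(c)] The maps $u\mapsto(au,0)$ and $(u,u')\mapsto u$ give morphisms $M\to\theta M\to M$, the second by \eqref{loc}. Through \eqref{main}, they give morphisms $H_\nu\to\vartheta_sH_\nu\to H_\nu$ with composite $a\in\hc$. Their degrees are positive and add up to two, so both have degree one.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{D}]
Let $\rad$ denote the radical of the category of projectives. Consider the following property, which is preserved by equivalences.
\begin{itemize}
\item[($*$)] If $P$ and $P'$ are indecomposable projectives with $\dim\End(P)=6$, and if $\phi:P\to P'$ lies in $\rad\setminus\rad^2$, then there is $\psi:P'\to P$ in $\rad$ with $\psi\phi\notin\rad^3$.
\end{itemize}
For both $\Eq$ and $\Ec$, the power $\rad^k$ consists of the morphisms of degree at least $k$. The condition $\dim\End(P)=6$ says that $P$ is a hexagon.

Property ($*$) holds for $Y'$-graded $\Eq$-modules. By (a), it is enough to treat a non-zero $\phi:H_\nu\to Q_B$ of degree one in $\Kcat$. Choose $\psi$ as in (b), so that $\psi\phi\neq0$ in $E$. Suppose that $\psi\phi$ vanishes in $\Eq$. Then it acts by the same non-zero element of $\h$ on all six alcoves around $\nu$. So the support of $Q_B$ contains them all, which forces $Q_B$ to be the star centered at $\nu$. By (b) and (c), $\psi\phi$ is then a multiple of $a\in\hc$. This acts on each of the six alcoves by a coroot of its outer wall. These coroots are not all proportional, a contradiction.

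Property ($*$) fails for $\Rcat_\Lambda$. Take $\phi$ to be the morphism $H_\nu\to\vartheta_sH_\nu$ of (c). By (a), (b) and (c), the degree two part of any composite $\psi\phi$ is a multiple of $a\in\hc$. This is zero in $\Ec$.
\end{proof}

\begin{thebibliography}{ABBGM}

\bibitem[Abe]{Abe} N. Abe, A Hecke action on $G_1T$-modules, arXiv:1904.11350.

\bibitem[ADL]{ADL} I. \'Agoston, V. Dlab and E. Luk\'acs, Quasi-hereditary extension algebras, {\em Algebr. Represent. Theory} {\bf 6} (2003), 97--117.

\bibitem[AK]{AK} T. Akasaka and M. Kashiwara, Finite-dimensional representations of quantum affine algebras, {\em Publ. Res. Inst. Math. Sci.} {\bf 33} (1997), 839--867.

\bibitem[AJS]{AJS} H. H. Andersen, J. C. Jantzen and W. Soergel, Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$, {\em Ast\'erisque} {\bf 220} (1994).

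\bibitem[AF1]{AF1} T. Arakawa and P. Fiebig, On the restricted Verma modules at the critical level, {\em Trans. Amer. Math. Soc.} {\bf 364} (2012), 4683--4712.

\bibitem[AF2]{AF2} T. Arakawa and P. Fiebig, The linkage principle for restricted critical level representations of affine Kac--Moody algebras, {\em Compos. Math.} {\bf 148} (2012), 1787--1810.

\bibitem[ABBGM]{ABBGM} S. Arkhipov, R. Bezrukavnikov, A. Braverman, D. Gaitsgory and I. Mirkovi\'c, Modules over the small quantum group and semi-infinite flag manifold, {\em Transform. Groups} {\bf 10} (2005), 279--362.

\bibitem[BGS]{BGS} A. Beilinson, V. Ginzburg and W. Soergel, Koszul duality patterns in representation theory, {\em J. Amer. Math. Soc.} {\bf 9} (1996), 473--527.

\bibitem[BL]{BL} R. Bezrukavnikov and Q. Lin, Highest weight modules at the critical level and noncommutative Springer resolution, arXiv:1108.1906.

\bibitem[BY]{BY} R. Bezrukavnikov and Z. Yun, On Koszul duality for Kac--Moody groups, {\em Represent. Theory} {\bf 17} (2013), 1--98.

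\bibitem[BS]{BS} J. Brundan and C. Stroppel, Semi-infinite highest weight categories, arXiv:1808.08022.

\bibitem[CPS1]{CPS1} E. Cline, B. Parshall and L. Scott, Infinitesimal Kazhdan--Lusztig theories, {\em Contemp. Math.} {\bf 139} (1992), 43--73.

\bibitem[CPS2]{CPS2} E. Cline, B. Parshall and L. Scott, Abstract Kazhdan--Lusztig theories, {\em T\^ohoku Math. J.} {\bf 45} (1993), 511--534.

\bibitem[F1]{F1} P. Fiebig, Sheaves on affine Schubert varieties, modular representations, and Lusztig's conjecture, {\em J. Amer. Math. Soc.} {\bf 24} (2011), 133--181.

\bibitem[F2]{F2} P. Fiebig, On the restricted projective objects in the affine category $\Ocat$ at the critical level, arXiv:1103.1540.

\bibitem[F3]{F3} P. Fiebig, On the subgeneric restricted blocks of affine category $\Ocat$ at the critical level, arXiv:1206.0683.

\bibitem[FL]{FL} P. Fiebig and M. Lanini, Sheaves on the alcoves and modular representations I, arXiv:1801.03959.

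\bibitem[FG]{FG} E. Frenkel and D. Gaitsgory, Localization of $\hg$-modules on the affine Grassmannian, {\em Ann. of Math.} {\bf 170} (2009), 1339--1381.

\bibitem[H]{H} J. E. Humphreys, {\em Representations of Semisimple Lie Algebras in the BGG Category $\Ocat$}, Amer. Math. Soc., 2008.

\bibitem[KT1]{KT1} M. Kashiwara and T. Tanisaki, Kazhdan--Lusztig conjecture for affine Lie algebras with negative level I, II, {\em Duke Math. J.} {\bf 77} (1995), 21--62, and {\bf 84} (1996), 771--813.

\bibitem[KT2]{KT2} M. Kashiwara and T. Tanisaki, Characters of irreducible modules with non-critical highest weights over affine Lie algebras, in: {\em Representations and Quantizations (Shanghai, 1998)}, 2000, pp.~275--296.

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Tensor structures arising from affine Lie algebras I--IV, {\em J. Amer. Math. Soc.} {\bf 6} (1993) and {\bf 7} (1994).

\bibitem[L]{L} G. Lusztig, Intersection cohomology methods in representation theory, in: {\em Proceedings of the ICM (Kyoto, 1990)}, pp.~155--174.

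\bibitem[M]{M} O. Mathieu, Classification of irreducible weight modules, {\em Ann. Inst. Fourier} {\bf 50} (2000), 537--592.

\bibitem[RY]{RY} S. Raskin and D. Yang, Affine Beilinson--Bernstein localization at the critical level, {\em Ann. of Math.} {\bf 200} (2024), 487--527.

\bibitem[S]{S} W. Soergel, Kategorie $\Ocat$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe, {\em J. Amer. Math. Soc.} {\bf 3} (1990), 421--445.

\end{thebibliography}

\end{document}
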